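\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\def\bR{\mathbb R}
\def\D{\Delta}\def\L{\Lambda}\def\s{\sigma}\def\f{\varphi}\def\e{\varepsilon}\def\O{\Omega}
\def\supp{{\rm supp}\,}\def\dom{{\rm dom}\,}\def\capa{{\rm cap}\,}\def\loc{{\rm loc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Essential self-adjointness and the Wiener test]
{On essential self-adjointness and the Wiener test for polyharmonic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the operator $(-\D)^m+V$, $m\geq 2$, with a nonnegative potential $V\in L^2_\loc(\bR^n)$, and the Dirichlet problem for $(-\D)^m$ in an arbitrary bounded domain. We prove that this operator is essentially self-adjoint on $C_0^\infty(\bR^n)$ for every such $V$ if and only if $n\leq 4m$. For $n>4m$ its deficiency indices can be infinite. In particular, Kato's theorem on Schr\"odinger operators extends to $\D^2+V$ in dimensions $n\leq 8$ and in no others. We also answer a question of Maz'ya by showing that the Wiener test for $(-\D)^m$ fails for $m=2$, $n\geq 8$ and for $m\geq 3$, $n\geq 2m+3$. These are exactly the dimensions $n>2m$ not covered by his theorem. Unless $(m,n)=(2,8)$, the solution with a smooth compactly supported right-hand side can even be unbounded.
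\end{abstract}
\maketitle

\section{Introduction}
We consider the symmetric operator
\begin{equation}\label{1.1}
H_Vu=(-\D)^mu+Vu,\qquad \dom H_V=C_0^\infty(\bR^n),
\end{equation}
in $L^2(\bR^n)$ and the Dirichlet problem
\begin{equation}\label{1.2}
(-\D)^mu=f,\qquad u\in H_0^m(\O),\quad f\in C_0^\infty(\O),
\end{equation}
in a bounded domain $\O\subset\bR^n$. The potential in \eqref{1.1} satisfies
\begin{equation}\label{1.3}
V\geq 0,\qquad V\in L^2_\loc(\bR^n).
\end{equation}
Local square integrability is the least one must assume for $H_V$ to be defined. No smoothness of $\partial\O$ is required in \eqref{1.2}.

For $m=1$ the self-adjointness problem was settled by T.~Kato \cite{Kat}, following work of B.~Simon \cite{Sim}.

\begin{theorem}[Kato]\label{th1.1}
If $m=1$ and \eqref{1.3} holds, then $H_V$ is essentially self-adjoint for every $n$.
\end{theorem}

The proof rests on Kato's inequality, which has no counterpart for $m\geq2$. The higher order criteria known to us (see e.g.\ \cite{Sch,Kel,Dung}) impose local conditions of Sobolev or Stummel type on $V$. Such conditions follow from \eqref{1.3} when $n<4m$, but not when $n\geq 4m$. Sign conditions do suffice at the level of quadratic forms \cite{BreBro}, but this does not give essential self-adjointness.

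The closest earlier work is that of F.~Gesztesy and M.~Hunziker \cite{GesHun} on $(-\D)^m+c|x|^{-2m}$ with domain $C_0^\infty(\bR^n\setminus\{0\})$. For $m=2$, $n\geq 8$ this operator is essentially self-adjoint for all $c\geq0$. For $m=5$, $n=20$ it is not so for certain $c>0$, but in that case the potential is not locally square integrable. As far as we know, it has remained open whether Theorem \ref{th1.1} extends to $m\geq 2$, even for $\D^2+V$.

We turn to problem \eqref{1.2}, with $n>2m$. The point $0\in\partial\O$ is called regular if $u(x)\to0$ as $\O\ni x\to 0$ for every $f\in C_0^\infty(\O)$. Let $\capa$ be the $m$-harmonic capacity (see Section \ref{s2.2}) and let $B_\rho=\{|x|<\rho\}$. The Wiener condition is
\begin{equation}\label{1.4}
\int_0^1\frac{\capa(\overline B_\rho\setminus\O)}{\rho^{\,n-2m+1}}\,d\rho=\infty .
\end{equation}
Wiener's criterion for $m=1$ was extended by V.~Maz'ya \cite{Maz02} as follows.

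\begin{theorem}[Maz'ya]\label{th1.2}
Let $m=2$ and $n\in\{5,6,7\}$, or let $m\geq3$ and $n\in\{2m+1,2m+2\}$. Then the point $0\in\partial\O$ is regular if and only if \eqref{1.4} holds.
\end{theorem}

The restriction on $n$ comes from a weighted positivity inequality that is false in higher dimensions. Maz'ya asked whether the theorem itself remains true there (see \cite{Maz02,Maz18}). Counterexamples are known for other fourth order operators with constant coefficients \cite{MazNaz}, but we know of none for $(-\D)^m$. Sharp bounds for derivatives of solutions in dimensions $n\leq 2m+1$ are given in \cite{MayMaz}.

The present paper answers both questions for all $m$ and $n$.

\begin{theorem}\label{th1.3}
Let $m\geq 2$. Then:

{\rm (i)} If $n\leq 4m$, then $H_V$ is essentially self-adjoint for every $V$ satisfying \eqref{1.3}.

{\rm (ii)} If $n>4m$, then for every $\e>0$ there is $V\geq0$ with $\supp V\subset\overline B_1$ and $\|V\|_{L^2}<\e$ such that both deficiency indices of $H_V$ are infinite.
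\end{theorem}

\begin{theorem}\label{th1.4}
Let $m=2$ and $n\geq8$, or let $m\geq 3$ and $n\geq 2m+3$. Then there are a bounded domain $\O$ with $0\in\partial\O$ and a function $f\in C_0^\infty(\O)$ such that \eqref{1.4} holds, while the solution $u$ of \eqref{1.2} does not tend to zero at $0$. If $(m,n)\neq(2,8)$, then $u$ is unbounded in every neighborhood of $0$.
\end{theorem}

The new case in Theorem \ref{th1.3}, (i) is the critical dimension $n=4m$, where the sign of $V$ compensates for the failure of the embedding $H^{2m}\subset L^\infty$.

Our approach has parallels with two observations in V.~Mogilevskii's paper \cite{Mog} on ordinary differential equations with a degenerating weight. The first \cite[Proposition 4.2]{Mog} is that an integral representation of solutions turns convergence in the graph norm into uniform convergence. In Section 3 we prove an estimate of this kind for $H_V$, with a constant independent of $V$, and deduce essential self-adjointness from it. The second \cite[Lemma 5.10]{Mog} is that a function which vanishes on a set of positive measure has vanishing derivatives a.e.\ on that set. By contrast, one can force $u$ to vanish on a null set and leave its derivatives free. To do so we borrow the idea of a degenerating coefficient and let $V$ degenerate outside a thin spherical shell. The shell acts as the fulcrum of a lever, and in high dimensions it increases $|u|$ at the center. Both counterexamples iterate this effect.

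Several other ideas are borrowed. Testing an equation with the solution times the fundamental solution is Maz'ya's method \cite{Maz02}. The cut-off argument at infinity goes back to E.~Wienholtz \cite{Wie}. The removal of an error term by concentrated corrections in Section 4 is modeled on \cite{KenNad,ModSze}, where no sign constraint is present. Replacing a surface by many small balls is a standard device of homogenization \cite{CioMur}.

\section{Preliminaries}
\subsection{Notations}
From now on $m\geq2$, and functions are real-valued unless stated otherwise. We write $\|\cdot\|_p$ for the norm of $L^p=L^p(\bR^n)$, $H^s$ for the Sobolev spaces on $\bR^n$, and $H^\infty=\bigcap_sH^s$. The tensor of all derivatives of order $k$ is $\nabla^ku$. The unit sphere is $S$, and $\s$ is its surface measure normalized by $\s(S)=1$. We fix $0\leq\theta\in C_0^\infty(B_1)$ with $\int\theta=1$ and put $\theta_\e=\e^{-n}\theta(\cdot/\e)$.

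The operator $L=(-\D)^m+1$ maps $H^s$ isomorphically onto $H^{s-2m}$. Since $H_V$ is nonnegative and real, both its deficiency indices equal the dimension of
\begin{equation}\label{2.1}
\mathfrak N_V=\{u\in L^2:\ Lu+Vu=0\ \text{in the sense of distributions}\}.
\end{equation}

For $n>2m$ the fundamental solution of $(-\D)^m$ is $G(x)=\gamma|x|^{2m-n}$ with a constant $\gamma>0$. If $\chi\in C_0^\infty$, $0\leq\chi\leq1$ and $\chi=1$ near $0$, then
\begin{equation}\label{2.2}
E:=\chi G\geq0,\qquad (-\D)^mE=\delta_0-\zeta,\qquad \zeta\in C_0^\infty .
\end{equation}
We shall use the Hardy inequality
\begin{equation}\label{2.3}
\big\||x-x_0|^{-k}v\big\|_2\leq C\|\nabla^kv\|_2,\qquad v\in H^k,\quad 0\leq k<n/2 .
\end{equation}

\subsection{Capacity and capacitary potentials}\label{s2.2}
Let $n>2m$ and let $\dot H^m$ be the completion of $C_0^\infty$ in the norm $\|u\|_*=\|\nabla^mu\|_2$. By \eqref{2.3}, this space is embedded in $H^m_\loc$, and multiplication by a function from $C_0^\infty$ is bounded in it. Hence a sequence which converges in $\dot H^m$ and consists of functions polyharmonic in a fixed ball converges at each point of that ball.

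For an open set $\O$ denote by $X(\O)$ the closure of $C_0^\infty(\O)$ in $\dot H^m$. If $\O$ is bounded, then $X(\O)=H_0^m(\O)$, and \eqref{1.2} means that $u\in X(\O)$ and $(u,\f)_*=\int f\f$ for all $\f\in X(\O)$.

For a compact set $K$ let
\[
\capa K=\inf\{\|\f\|_*^2:\ \f\in C_0^\infty,\ \f=1\text{ near }K\}.
\]
This capacity is monotone, and $\capa(rK)=r^{n-2m}\capa K$. Let $\Pi_K$ be the orthoprojection onto $X(\bR^n\setminus K)$. The capacitary potential of $K$ is $U_K=(I-\Pi_K)\f$, where $\f$ is any function from $\dot H^m$ equal to $1$ near $K$. It is polyharmonic outside $K$, equals $1$ a.e.\ on $K$, and satisfies $\|U_K\|_*^2=\capa K$.

If $\mu\geq0$ is a compactly supported measure with finite energy $I(\mu)=\iint G(x-y)\,d\mu(x)\,d\mu(y)$, then (see e.g.\ \cite{Lan})
\begin{equation}\label{2.4}
G*\mu\in\dot H^m,\qquad \|G*\mu\|_*^2=I(\mu),\qquad (G*\mu,\f)_*=\int\f\,d\mu,\quad\f\in C_0^\infty .
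\end{equation}

\subsection{The potential of the unit sphere}
Both counterexamples depend on the number
\[
\L=\L(m,n)=\prod_{j=0}^{m-2}\frac{n/2+j}{m+j}.
\]

\begin{lemma}\label{lem2.1}
Let $n>2m$ and $P=G*\s$. Then:

{\rm (i)} $P\in C^{2m-2}(\bR^n)$, $P(0)=\gamma$, and $P=\gamma/\L$ on $S$.

{\rm (ii)} $\L(2,8)=2$. Moreover, $\L>2$ if $m=2$, $n\geq9$ or if $m\geq3$, $n\geq 2m+3$. In particular, $\L>2$ whenever $n>4m$.
\end{lemma}
\begin{proof}
(i) Near the origin the derivatives of $G$ of order at most $2m-2$ are $O(|x|^{2-n})$. Moreover, $\int_{|x-y|<t}|x-y|^{2-n}d\s(y)\leq Ct$ uniformly in $x$. This gives the smoothness of $P$, and $P(0)=\gamma$ is obvious.

For $|x|=r<1$ the value $P(x)$ is the mean of $G$ over the sphere of radius $r$ centered at a unit vector $e$. Write $(a)_k=a(a+1)\cdots(a+k-1)$. Then $\D^kG(e)=\gamma4^k(n/2-m)_k(1-m)_k$, and Pizzetti's mean value formula gives
\begin{equation}\label{2.5}
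P(x)=\sum_{k=0}^{m-1}\frac{r^{2k}\D^kG(e)}{4^kk!\,(n/2)_k}=\gamma\sum_{k=0}^{m-1}\frac{(n/2-m)_k(1-m)_k}{k!\,(n/2)_k}\,r^{2k}.
\end{equation}
By the Chu--Vandermonde identity, the last sum at $r=1$ equals $(m)_{m-1}/(n/2)_{m-1}=1/\L$.

(ii) The number $\L(m,n)$ increases with $n$, and $\L(2,n)=n/4$. Put $\lambda_m=\L(m,2m+3)=\prod_{k=m}^{2m-2}(1+\frac3{2k})$. Then $\lambda_3=33/16>2$ and
\[
\frac{\lambda_{m+1}}{\lambda_m}=\frac{(1+\frac3{4m-2})(1+\frac3{4m})}{1+\frac3{2m}}>1 .\qedhere
\]
\end{proof}

\section{Uniform estimates and essential self-adjointness for $n\leq4m$}
\begin{lemma}\label{lem3.1}
Let $n=4m$ and let $E$ be as in \eqref{2.2}. Then for all $v\in H^\infty$ and $x_0\in\bR^n$
\begin{equation}\label{3.1}
v(x_0)^2\leq 2\int E(x_0-x)\,v(x)\,(-\D)^mv(x)\,dx+C\|v\|_{H^{2m}}^2 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{2.2}, $v^2=E*(-\D)^m(v^2)+\zeta*v^2$, and the last term is at most $C\|v\|_2^2$. The Leibniz formula gives
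\[
\big|(-\D)^m(v^2)-2v(-\D)^mv\big|\leq C\sum_{k=1}^{2m-1}|\nabla^kv|\,|\nabla^{2m-k}v| .
\]
Since $E(x)\leq\gamma|x|^{-2m}$, the integral of the $k$-th term against $E(x_0-x)$ is at most
\[
C\big\||x-x_0|^{-(2m-k)}\nabla^kv\big\|_2\,\big\||x-x_0|^{-k}\nabla^{2m-k}v\big\|_2 .
\]
Both $k$ and $2m-k$ are less than $2m=n/2$. By \eqref{2.3}, the product is at most $C\|\nabla^{2m}v\|_2^2$.
\end{proof}

For $n\leq 4m$ and $0<s<2m$ we also have
\begin{equation}\label{3.2}
\|vw\|_2\leq C_s\|v\|_{H^s}\|w\|_{H^{2m-s}} .
\end{equation}
Indeed, the numbers $t_1=\frac{n}{4m}s$ and $t_2=\frac n{4m}(2m-s)$ lie in $(0,n/2)$ and have sum $n/2$. It remains to apply H\"older's inequality and the embeddings $H^{t_i}\subset L^{q_i}$, where $1/q_i=1/2-t_i/n$.

\begin{proposition}\label{pr3.2}
Let $n\leq4m$. There is $\e_0>0$ such that the following statements hold whenever $V\geq0$, $\|V\|_2\leq\e_0$, $w\in L^2$ and $Lw+Vw=f$:

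{\rm (i)} if $f=0$, then $w=0$;

{\rm (ii)} if $f\in H^{s-2m}$ with $s\in\{\frac12,1,\frac32,\dots,2m-\frac12\}$, then $w\in H^s$;

{\rm (iii)} if $f\in L^2\cap L^p$ with $2<p<\infty$, then $w\in L^\infty$.
\end{proposition}
\begin{proof}
We begin with smooth data. Let $0\leq V'\in C_0^\infty$, $\|V'\|_2\leq\e_0$ and $\f\in C_0^\infty$. Then $v=(L+V')^{-1}\f$ belongs to $H^\infty$, and
\begin{equation}\label{3.3}
\|v\|_{H^{2m}}\leq C\big(\|\f\|_2+\e_0\|v\|_\infty\big).
\end{equation}
We claim that, for sufficiently small $\e_0=\e_0(m,n)$ and every $p>2$,
\begin{equation}\label{3.4}
\|v\|_\infty\leq C_p\big(\|\f\|_2+\|\f\|_p\big),
\end{equation}
where $C_p$ does not depend on $V'$. For $n<4m$ this follows from \eqref{3.3} and the embedding $H^{2m}\subset L^\infty$. Let $n=4m$. Since $V'\geq0$, we have $v(-\D)^mv\leq|v||\f|$. Also $E\geq 0$, and $E\in L^{p'}$ for the conjugate exponent $p'<2$. Thus \eqref{3.1} and \eqref{3.3} give
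\[
\|v\|_\infty^2\leq2\|E\|_{p'}\|\f\|_p\|v\|_\infty+C\|\f\|_2^2+C\e_0^2\|v\|_\infty^2 ,
\]
and \eqref{3.4} follows once $C\e_0^2\leq1/2$.

Now choose $0\leq V_j\in C_0^\infty$ with $\|V_j\|_2\leq\e_0$ and $V_j\to V$ in $L^2$.

(i) Let $\f\in C_0^\infty$ and $v_j=(L+V_j)^{-1}\f$. Test the equation for $w$ with $\chi(\cdot/R)v_j$ and let $R\to\infty$. Since $v_j\in H^{2m}\cap L^\infty$, we get $\int w\,(L+V)v_j=0$. Therefore
\[
\Big|\int w\f\Big|=\Big|\int w\,(V-V_j)v_j\Big|\leq\|w\|_2\|V-V_j\|_2\|v_j\|_\infty .
\]
By \eqref{3.4} the right-hand side tends to zero. Hence $w=0$.

(ii) By \eqref{3.2} and duality, multiplication by $V$ maps $H^s$ into $H^{s-2m}$ with norm at most $C_s\e_0$. Only finitely many $s$ are involved. After decreasing $\e_0$, the operator $L+V:H^s\to H^{s-2m}$ is therefore bijective for each of them. So the equation has a solution in $H^s$, and by (i) this solution is $w$.

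(iii) Take $\f_j\in C_0^\infty$ converging to $f$ in $L^2\cap L^p$. By \eqref{3.3} and \eqref{3.4}, the functions $(L+V_j)^{-1}\f_j$ are bounded in $L^2\cap L^\infty$. A weak limit point $v\in L^2\cap L^\infty$ satisfies $Lv+Vv=f$, and $v=w$ by (i).
\end{proof}

\begin{proposition}\label{pr3.3}
Let $n\leq4m$ and let $V$ satisfy \eqref{1.3}. If $u,f\in L^2_\loc$ and $Lu+Vu=f$, then $u\in H_\loc^{2m-1/2}$. If in addition $f\in L^p_\loc$ for some $p>2$, then $u\in L^\infty_\loc$.
\end{proposition}
\begin{proof}
Every point is the center of a ball $B$ with $\|V\mathbf 1_B\|_2\leq\e_0$. For $\eta\in C_0^\infty(B)$ we have
\begin{equation}\label{3.5}
(L+V\mathbf 1_B)(\eta u)=\eta f+[L,\eta]u,
\end{equation}
where the commutator has order $2m-1$ and coefficients in $C_0^\infty$. Suppose that $u\in H^t_\loc$ with $t\in\{0,\frac12,\dots,2m-1\}$. Then the right-hand side of \eqref{3.5} belongs to $H^{t+1/2-2m}$, and Proposition \ref{pr3.2}, (ii) gives $u\in H^{t+1/2}_\loc$. The first statement follows by induction.

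Consequently $[L,\eta]u\in H^{1/2}$, and $H^{1/2}\subset L^q$ for some $q>2$. The second statement now follows from \eqref{3.5} and Proposition \ref{pr3.2}, (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1.3}, {\rm (i)}]
Let $u\in\mathfrak N_V$. By Proposition \ref{pr3.3}, $u\in H^m_\loc$. In view of \eqref{3.2} with $s=m$, the identity
\begin{equation}\label{3.6}
\int\big(\nabla^mu\cdot\nabla^m\f+(1+V)u\f\big)\,dx=0
\end{equation}
extends from $\f\in C_0^\infty$ to all compactly supported $\f\in H^m$.

Fix $\eta_1\in C_0^\infty$ with $0\leq\eta_1\leq1$ and $\eta_1=1$ on $B_1$. Put $\eta=\eta_1(\cdot/R)$, $a_0=\|u\|_2$ and $a_k=R^k\|\eta^k\nabla^ku\|_2$ for $1\leq k\leq m$. The constants below do not depend on $R$. One integration by parts gives $a_k^2\leq Ca_{k-1}(a_k+a_{k+1})$ for $1\leq k<m$. By induction on $k$ this yields $a_k\leq\e a_{k+1}+C_\e a_0$ for every $\e>0$, and hence
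\[
a_k\leq\e a_m+C_\e a_0,\qquad 0\leq k<m .
\]
Take $\f=\eta^{2m}u$ in \eqref{3.6}. We have
\[
|\nabla^m\f-\eta^{2m}\nabla^mu|\leq C\sum_{k<m}R^{k-m}\eta^{m+k}|\nabla^ku|.
\]
Dropping the nonnegative term containing $V$, we obtain
\[
a_m^2+R^{2m}\int\eta^{2m}u^2\,dx\leq Ca_m\sum_{k<m}a_k\leq\tfrac12a_m^2+Ca_0^2 .
\]
Thus $\int_{B_R}u^2\leq CR^{-2m}\|u\|_2^2$ for all $R$, so $u=0$. Hence $\mathfrak N_V=\{0\}$.
\end{proof}

The same estimates give uniform convergence of spectral expansions.

\begin{corollary}\label{cor3.4}
Let $n\leq4m$ and let $V$ satisfy \eqref{1.3}. Let $A$ be the closure of $H_V$ and let $\mathcal E$ be its spectral measure. Then for every $y\in\dom A^2$ and every ball $B$ we have $\mathcal E([0,\lambda])y\to y$ in $L^\infty(B)$ as $\lambda\to\infty$.
\end{corollary}
\begin{proof}
The function $f=(A+1)y$ lies in $\dom A$. By Proposition \ref{pr3.3}, $f\in H^{1/2}_\loc\subset L^p_\loc$ for some $p>2$, and then $y\in L^\infty_\loc$. By the closed graph theorem, restriction to $B$ is a bounded map from $\dom A^2$, with the graph norm, into $L^\infty(B)$. Finally, $\mathcal E([0,\lambda])y\to y$ in this graph norm.
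\end{proof}

\section{Nonnegative potentials with infinite deficiency indices for $n>4m$}
Throughout this section $n>4m$. The first lemma shows that a nonnegative potential can absorb part of a source of unit mass, leaving a remainder of smaller total variation.

\begin{lemma}\label{lem4.1}
There are $g,W\in C_0^\infty(B_2)$ and $b\in(0,1)$ such that, with $\Phi=G*g$,
\begin{equation}\label{4.1}
W\geq0,\qquad\int g=1,\qquad\|g+W\Phi\|_1=b .
\end{equation}
Moreover, $|\Phi(x)|\leq C(1+|x|)^{2m-n}$ and $\Phi\in L^2$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem2.1}, (ii) we can choose $b$ with $(\L-1)^{-1}<b<1$. The function $(1+b)P-bG$ is continuous outside the origin, and on $S$ it equals $\gamma\big((1+b)/\L-b\big)<0$. Put
\[
g=(1+b)\,\s*\theta_\e-b\,\theta_\e .
\]
Then $\int g=1$ and $\Phi=((1+b)P-bG)*\theta_\e$. For small $\e$ the smooth function $\Phi$ is therefore negative on $\supp(\s*\theta_\e)$. Define $W=-(1+b)(\s*\theta_\e)/\Phi$ where $\Phi<0$, and $W=0$ elsewhere. Then $0\leq W\in C_0^\infty(B_2)$ and $g+W\Phi=-b\theta_\e$, which proves \eqref{4.1}. The bound for $\Phi$ holds because $g\in C_0^\infty$, and it implies $\Phi\in L^2$ because $2(n-2m)>n$.
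\end{proof}

\begin{proposition}\label{pr4.2}
There is a constant $C_0=C_0(m,n)$ with the following property. Let $0\neq f\in C_0^\infty$ and $r>0$. Then for all sufficiently small $h>0$ there are $w_h,Z_h\in C_0^\infty$, supported in the $r$-neighborhood of $\supp f$, such that $Z_h\geq0$ and

{\rm (i)} $\|w_h\|_2+\|Z_h\|_2\leq C_0\|f\|_1^{1/2}$;

{\rm (ii)} $\|w_h\|_1+\|Z_h\|_1\to0$ as $h\to0$;

{\rm (iii)} $\limsup\limits_{h\to0}\|f+(-\D)^mw_h+Z_hw_h\|_1\leq b\|f\|_1$.
\end{proposition}
\begin{proof}
Take $E$ as in \eqref{2.2} with $\supp\chi\subset B_{r/2}$. Divide $\bR^n$ into cubes $Q_i$ with side $h$ and centers $x_i$, and put $c_i=\int_{Q_i}f$. Then $\sum|c_i|\leq\|f\|_1$ and $|c_i|\leq\|f\|_\infty h^n$. Unless stated otherwise, sums run over the finitely many $i$ with $c_i\neq0$. For these $i$ let
\[
\rho_i=|c_i|^{1/(n-4m)},\qquad g_i(x)=\rho_i^{-n}g\Big(\frac{x-x_i}{\rho_i}\Big),\qquad W_i(x)=\rho_i^{-2m}W\Big(\frac{x-x_i}{\rho_i}\Big).
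\]
Then $\Phi_i:=G*g_i=\rho_i^{2m-n}\Phi((\cdot-x_i)/\rho_i)$, and \eqref{4.1} gives
\begin{equation}\label{4.2}
\|g_i+W_i\Phi_i\|_1=b .
\end{equation}
Since $n/(n-4m)>1$, we have $\max\rho_i=o(h)$. For small $h$ the supports of $g_i$ and $W_i$ thus lie in the ball $|x-x_i|<h/4$. Define
\[
\nu_h=\sum c_ig_i,\qquad Z_h=\sum W_i,\qquad w_h=E*(\nu_h-f).
\]
For small $h$ these functions have the required supports. The $W_i$ have disjoint supports, so
\begin{equation}\label{4.3}
\begin{gathered}
\|Z_h\|_2^2=\|W\|_2^2\sum\rho_i^{n-4m}\leq\|W\|_2^2\|f\|_1,\\
\|Z_h\|_1=\|W\|_1\sum\rho_i^{n-2m}\leq\|W\|_1\|f\|_1\max\rho_i^{2m}\to0 .
\end{gathered}
\end{equation}

The function $\nu_h-f$ has zero integral over every cube of the partition, and $\|\nu_h-f\|_1\leq(1+\|g\|_1)\|f\|_1$. Hence for every $F\in L^1$
\[
\|F*(\nu_h-f)\|_1\leq(1+\|g\|_1)\|f\|_1\sup_{|y|\leq\sqrt n\,h}\|F(\cdot-y)-F\|_1\to0 .
\]
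Taking $F=E$ and $F=\zeta$, we get
\begin{equation}\label{4.4}
\|w_h\|_1\to0,\qquad\|\zeta*(\nu_h-f)\|_1\to0 .
\end{equation}
Together with \eqref{4.3}, this proves (ii).

Next let $w_h'=\sum c_i\mathbf 1_{Q_i}\Phi_i$. We claim that
\begin{equation}\label{4.5}
\|w_h-w_h'\|_\infty\leq M
\end{equation}
with $M$ independent of $h$. Let $x$ lie in a cube $Q_i$ of the partition. If $c_i\neq0$ and $h$ is small, then $E*g_i(x)=\Phi_i(x)$, because $\chi=1$ near $0$. For $j\neq i$ we have $|x-x_j|\geq h/2$, and therefore
\[
|c_j\,E*g_j(x)|\leq C\|f\|_\infty h^n|x-x_j|^{2m-n}\leq C\|f\|_\infty\int_{Q_j}|x-y|^{2m-n}dy .
\]
The cubes with $c_j\neq0$ lie in a fixed bounded set, so the sum of these terms is bounded uniformly in $x$ and $h$. Since $E*f$ is bounded too, \eqref{4.5} follows.

The inequality $|\Phi_i(x)|\leq C|x-x_i|^{2m-n}$ gives $\|w_h'\|_1\leq Ch^{2m}\|f\|_1\to0$. By \eqref{4.4} and \eqref{4.5},
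\[
\|w_h-w_h'\|_2^2\leq M\|w_h-w_h'\|_1\to0 .
\]
On the other hand, the choice of $\rho_i$ gives
\[
\|w_h'\|_2^2\leq\|\Phi\|_2^2\sum c_i^2\rho_i^{4m-n}\leq\|\Phi\|_2^2\|f\|_1 .
\]
In view of \eqref{4.3}, statement (i) holds for small $h$ with $C_0=\|W\|_2+\|\Phi\|_2+1$.

Finally, \eqref{2.2} yields
\[
f+(-\D)^mw_h+Z_hw_h=\sum c_i(g_i+W_i\Phi_i)+Z_h(w_h-w_h')-\zeta*(\nu_h-f).
\]
By \eqref{4.2}, the first term on the right has $L^1$-norm at most $b\|f\|_1$. The other two tend to zero in $L^1$ by \eqref{4.3}--\eqref{4.5}. This proves (iii).
\end{proof}

\begin{theorem}\label{th4.3}
For every open ball $B\subset\bR^n$ and every $\e>0$ there are $u,V\in L^2$ with compact supports in $B$ such that
\[
u\neq0,\qquad V\geq0,\qquad\|V\|_2<\e,\qquad(-\D)^mu+Vu=-u .
\]
\end{theorem}
\begin{proof}
Fix $q\in(b,1)$ and a nonzero $u_0\in C_0^\infty(B)$, and put $V_0=0$. Choose $r_k>0$ with $\sum_{k\geq0}r_k<{\rm dist}(\supp u_0,\partial B)$. We construct $u_k,V_k\in C_0^\infty$ with $V_k\geq0$ and $\|u_k-u_0\|_1\leq\frac12\|u_0\|_1$.

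Suppose that $u_k$ and $V_k$ are given, and let $f_k=Lu_k+V_ku_k$. Then $\supp f_k\subset\supp u_k$, and $f_k\neq0$ because $\int f_ku_k\geq\|u_k\|_2^2>0$. Apply Proposition \ref{pr4.2} to $f_k$ and $r_k$, and put
\[
u_{k+1}=u_k+w_h,\qquad V_{k+1}=V_k+Z_h .
\]
Then
\[
f_{k+1}=\big(f_k+(-\D)^mw_h+Z_hw_h\big)+(1+V_k)w_h+Z_hu_k .
\]
The functions $V_k$ and $u_k$ are bounded, so the last two terms tend to zero in $L^1$ as $h\to0$. We can therefore fix $h$ so small that
\begin{gather*}
\|f_{k+1}\|_1\leq q\|f_k\|_1,\qquad\|u_{k+1}-u_k\|_1\leq2^{-k-2}\|u_0\|_1,\\
\|u_{k+1}-u_k\|_2+\|V_{k+1}-V_k\|_2\leq C_0\|f_k\|_1^{1/2}.
\end{gather*}

It follows that $\|f_k\|_1\leq q^k\|f_0\|_1$, and that $u_k\to u$ and $V_k\to V\geq0$ in $L^2$. All supports stay in a fixed compact subset of $B$. Since $V_ku_k\to Vu$ and $f_k\to0$ in $L^1$, we have $Lu+Vu=0$ in the sense of distributions. The inequality $\|u-u_0\|_1\leq\frac12\|u_0\|_1$ shows that $u\neq0$. Finally,
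\[
\|V\|_2\leq C_0(1-\sqrt q)^{-1}\|Lu_0\|_1^{1/2},
\]
and this is less than $\e$ if $u_0$ is multiplied by a small constant at the start.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1.3}, {\rm (ii)}]
Choose pairwise disjoint balls $B^{(j)}\subset B_1$, $j\geq1$. Let $u^{(j)},V^{(j)}$ be given by Theorem \ref{th4.3} for the ball $B^{(j)}$ and the number $2^{-j}\e$. Put $V=\sum_jV^{(j)}$. Then $\|V\|_2<\e$ and $Vu^{(j)}=V^{(j)}u^{(j)}$. Thus the mutually orthogonal nonzero functions $u^{(j)}$ all belong to the space \eqref{2.1}.
\end{proof}

\section{The Wiener test for the polyharmonic equation}
In this section $n>2m$.

\subsection{Preliminary results}
A Dirichlet condition on the whole of $S$ would also annihilate the normal derivative. We use instead a family of small balls which is large enough to fix the values of a function on $S$, but too small to affect its gradient.

\begin{lemma}\label{lem5.1}
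For small $\e>0$ there are compact sets $K_\e\subset\{\frac12<|x|<2\}$, each a finite union of pairwise disjoint closed balls, such that
\[
U_{K_\e}(0)\to\L,\qquad\capa K_\e\to\L/\gamma\qquad(\e\to0).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem2.1}, $I(\s)=\gamma/\L$. The function $U=P/I(\s)$ belongs to $C^m(\bR^n)$, since $2m-2\geq m$. It is polyharmonic in $B_1$, and by \eqref{2.4}
\[
U=1\ \text{ on }S,\qquad U(0)=\L,\qquad\|U\|_*^2=1/I(\s).
\]
Define $d>0$ by $d^{\,n-1}=\e^{\,n-2m+1}$. Since $m\geq2$, we have $d\to0$ and $\e=o(d)$ as $\e\to0$. Let $y_1,\dots,y_N$ be a maximal $d$-separated subset of $S$, so that $N\leq Cd^{1-n}=C\e^{2m-n-1}$. Let $K_\e$ be the union of the closed balls of radius $\e$ centered at the $y_i$.

We first approximate $U$ by a function equal to $1$ near $K_\e$. Fix $\psi\in C_0^\infty(B_3)$ with $\psi=1$ on $B_2$, and put
\[
\psi_\e=\sum_i\psi\Big(\frac{\cdot-y_i}\e\Big),\qquad\widetilde U_\e=U+\psi_\e(1-U).
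\]
For small $\e$ the summands have disjoint supports, so $\widetilde U_\e=1$ near $K_\e$. On $\supp\psi_\e$ we have $|1-U|\leq C\e$, whence $|\nabla^m(\widetilde U_\e-U)|\leq C\e^{1-m}$. Therefore
\begin{equation}\label{5.1}
\|\widetilde U_\e-U\|_*^2\leq CN\e^{\,n+2-2m}\leq C\e .
\end{equation}

Next we bound the capacity from below. Split $S$ into Borel sets $S_i$ lying within distance $d$ of $y_i$, and put $\s_\e=\sum_i\s(S_i)\theta_\e(\cdot-y_i)$. These are smooth probability densities supported in $K_\e$, and they converge weakly to $\s$. We have $\s(S_i)\leq Cd^{\,n-1}$. For $s\geq d$, at most $C(s/d)^{n-1}$ of the points $y_j$ lie within distance $s$ of $y_i$. Hence, for $|x-y_i|\leq\e$ and $d\leq t\leq1$, summation over dyadic values of $s$ gives
\begin{align*}
\int_{|x-y|<t}G(x-y)\s_\e(y)\,dy&\leq Cd^{\,n-1}\e^{2m-n}+Cd^{\,n-1}\sum_{0<|y_j-y_i|<2t}|y_j-y_i|^{2m-n}\\
&\leq C\e+Ct^{2m-1}.
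\end{align*}
Since $G$ is continuous outside the origin, this estimate and the weak convergence imply $I(\s_\e)\to I(\s)$. By \eqref{2.4},
\[
1=\int U_{K_\e}\s_\e\,dx=(U_{K_\e},G*\s_\e)_*\leq\|U_{K_\e}\|_*\,I(\s_\e)^{1/2}.
\]
Thus $\liminf_{\e\to0}\|U_{K_\e}\|_*^2\geq\|U\|_*^2$.

Since $U_{K_\e}=(I-\Pi_{K_\e})\widetilde U_\e$, the last inequality and \eqref{5.1} give
\[
\|\widetilde U_\e-U_{K_\e}\|_*^2=\|\widetilde U_\e\|_*^2-\|U_{K_\e}\|_*^2\to0 .
\]
So $U_{K_\e}\to U$ in $\dot H^m$. All these functions are polyharmonic in $B_{1/2}$, and both statements follow.
\end{proof}

\begin{lemma}\label{lem5.2}
Let $\O$ be a bounded open set containing $0$, let $f\in C_0^\infty(\O\setminus\{0\})$, and let $u$ solve \eqref{1.2}. Let $K$ be a compact set with $0\notin K$. For small $r>0$ let $u_r$ be the solution of the Dirichlet problem in $\O\setminus rK$ with the same $f$. Then
\[
\|u_r-u\|_*\to0,\qquad u_r(0)\to\big(1-U_K(0)\big)u(0)\qquad(r\to0).\]
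\end{lemma}
\begin{proof}
The function $u_r$ is the orthogonal projection of $u$ onto $X(\O\setminus rK)$. Dilations multiply the norm $\|\cdot\|_*$ by a constant. Hence
\[
v_r:=(u-u_r)(r\,\cdot)=(I-\Pi_r)\,u(r\,\cdot),
\]
where $\Pi_r$ is the orthoprojection onto $X_r=X(r^{-1}\O\setminus K)$. We have $X_r\subset X(\bR^n\setminus K)$, and each function from $C_0^\infty(\bR^n\setminus K)$ lies in $X_r$ for small $r$. Therefore $\Pi_r\to\Pi_K$ strongly.

Let $\f\in C_0^\infty$ be equal to $1$ near $K$. Then $(1-\f)u(r\,\cdot)\in X_r$. Since $u$ is smooth near $0$, we also have $\f\,u(r\,\cdot)\to u(0)\f$ in $\dot H^m$. Consequently
\[
v_r=(I-\Pi_r)\big(\f\,u(r\,\cdot)\big)\to u(0)U_K\quad\text{in }\dot H^m .
\]
The functions $v_r$ are polyharmonic in a fixed ball centered at $0$, so $v_r(0)\to u(0)U_K(0)$. Finally, $\|u-u_r\|_*=r^{n/2-m}\|v_r\|_*\to0$.
\end{proof}

\subsection{Construction of an irregular point}
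\begin{proof}[Proof of Theorem \ref{th1.4}]
Put $a=\L-1$. By Lemma \ref{lem2.1}, $a\geq1$, and $a>1$ unless $(m,n)=(2,8)$. By Lemma \ref{lem5.1} there are $c_0>0$ and finite unions $K_k\subset\{\frac12<|x|<2\}$ of disjoint closed balls such that
\begin{equation}\label{5.2}
|1-U_{K_k}(0)|>a\exp(-2^{-k}),\qquad\capa K_k\geq c_0,\qquad k\geq1 .
\end{equation}
Let $\O_0=B_1$. Take $u_0\in C_0^\infty(B_1)$ with $u_0=1$ on $B_{2/3}$, and put $f=(-\D)^mu_0$. Then $f=0$ on $B_{2/3}$.

We choose inductively numbers $r_k>0$ and points $x_k$, $k\geq1$. Put $\O_k=\O_{k-1}\setminus r_kK_k$, and let $u_k$ be the solution of the Dirichlet problem in $\O_k$ with right-hand side $f$. We require
\begin{gather}
r_1<\tfrac14,\qquad 0<|x_k|<\tfrac14r_k,\qquad r_{k+1}<\tfrac18|x_k|,\label{5.3}\\
|u_k(0)|\geq a\exp(-2^{-k})|u_{k-1}(0)|,\qquad\|u_k-u_{k-1}\|_*\leq2^{-k},\label{5.4}\\
|u_k(x_j)-u_{k-1}(x_j)|\leq2^{-k}|u_j(x_j)|,\qquad1\leq j<k,\label{5.5}\\
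|u_k(x_k)|\geq\tfrac12|u_k(0)|>0.\label{5.6}
\end{gather}
Suppose that the choices with indices less than $k$ have been made. By Lemma \ref{lem5.2} and \eqref{5.2}, condition \eqref{5.4} holds for all sufficiently small $r_k$. By \eqref{5.3}, the ball $|x-x_j|<|x_j|/2$ meets none of the removed sets, and $u_k-u_{k-1}$ is polyharmonic in it. Hence \eqref{5.5} also holds for small $r_k$. Having fixed $r_k$, we choose $x_k$ by the continuity of $u_k$ at $0$.

Now let
\[
\O=B_1\setminus\Big(\{0\}\cup\bigcup_{k\geq1}r_kK_k\Big).
\]
The removed balls are pairwise disjoint and accumulate only at $0$. So $\O$ is open and connected, $0\in\partial\O$, and $f\in C_0^\infty(\O)$.

By \eqref{5.4}, the sequence $u_k$ converges in $\dot H^m$ to a function $u$. This function belongs to every $X(\O_k)$ and satisfies $(u,\f)_*=\int f\f$ for all $\f\in C_0^\infty(\O)$. To see that $u\in X(\O)$, take $\chi$ as in \eqref{2.2}. For fixed $t>0$ and large $k$, multiplication by $1-\chi(\cdot/t)$ maps $C_0^\infty(\O_k)$ into $C_0^\infty(\O)$. Hence $(1-\chi(\cdot/t))u\in X(\O)$. Moreover,
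\[
\|\chi(\cdot/t)u\|_*\leq C\sum_{l=0}^m\big\||x|^{l-m}\nabla^lu\big\|_{L^2(B_{Ct})}\to0\qquad(t\to0)
\]
by \eqref{2.3}. Thus $u\in X(\O)$, and $u$ is the solution of \eqref{1.2}.

We have $x_j\in\O$, $x_j\to0$ and $u(x_j)=\lim_ku_k(x_j)$. From \eqref{5.4}--\eqref{5.6} we get
\[
|u(x_j)|\geq\tfrac12|u_j(x_j)|\geq\tfrac14|u_j(0)|\geq\frac{a^j}{4e}.
\]
Hence $u$ does not tend to zero at $0$, and it is unbounded near $0$ if $a>1$.

It remains to check \eqref{1.4}. For $2r_k\leq\rho\leq4r_k$ we have $\overline B_\rho\setminus\O\supset r_kK_k$, so $\capa(\overline B_\rho\setminus\O)\geq c_0r_k^{n-2m}$. By \eqref{5.3}, the intervals $[2r_k,4r_k]$ are pairwise disjoint and lie in $(0,1)$. Each contributes at least the same positive constant to the integral in \eqref{1.4}, which therefore diverges.
\end{proof}

\subsection{Example}
Consider the biharmonic case $m=2$, $n\geq5$. By \eqref{2.5} and the identity $P(x)=|x|^{4-n}P(x/|x|^2)$, the function $v=1-P/I(\s)$ is
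\[
v(x)=\begin{cases}\dfrac{n-4}4\,(|x|^2-1),&|x|\leq1,\\[2mm]
1-\dfrac n4|x|^{4-n}+\dfrac{n-4}4|x|^{2-n},&|x|\geq1.\end{cases}
\]
It is biharmonic outside $S$, tends to $1$ at infinity, and vanishes on $S$ with normal derivative $(n-4)/2\neq0$. The factor by which the sphere multiplies the amplitude is $|v(0)|=(n-4)/4$. Theorems \ref{th1.2}--\ref{th1.4} give three cases.

(1) For $5\leq n\leq7$ the factor is less than $1$. The Wiener test holds, and $\D^2+V$ is essentially self-adjoint for all $V$ satisfying \eqref{1.3}.

(2) For $n=8$ the factor equals $1$. Essential self-adjointness still holds, but the Wiener test fails.

(3) For $n\geq9$ the factor exceeds $1$. Both statements fail, and solutions of \eqref{1.2} can be unbounded.

\begin{remark}
Our arguments do not decide whether a solution of \eqref{1.2} can be unbounded when $(m,n)=(2,8)$.
\end{remark}

\end{document}
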